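\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\trop}{trop}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem1}{Theorem}
\newtheorem{theorem}{Theorem}[section]
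\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{situation}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{method}[theorem]{Method}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\title[Character sums over an arbitrary variety]{Square-root cancellation for character sums\\ over an arbitrary variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(V\) be a subvariety of \(\F_{q^n}=\F_q^n\) cut out by equations of degree at most \(d\). We show that the sum of a faithful multiplicative character of \(\F_{q^n}\) over \(V(\F_q)\) is bounded by \((d+2)^{16n}q^{\dim V/2}\), however small or singular \(V\) may be. When \(n\) is prime and \(q\) is large, nearly the same bound holds as soon as the order of the character on the norm one subgroup exceeds a threshold which is exponential in \(n\) and independent of \(q\). For characters of large order we also obtain the sharp estimate for incomplete sums in several variables predicted by Fu and Wan. These results follow from a height bound for the cohomology jumps of perverse sheaves on a torus.
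\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{situation}\label{sit:intro}
Let \(\F_{q^n}/\F_q\) be an extension of finite fields, and identify \(\F_{q^n}\) with \(\F_q^n\) by choosing a basis. This paper is about the incomplete sum
\[
S_V(\chi)=\sum_{x\in V(\F_q)}\chi(x),
\]
where
\begin{itemize}
\item \(\chi\) is a character of \(\F_{q^n}^{\times}\), extended by \(\chi(0)=0\), and
\item \(V\subseteq\A^n_{\F_q}\) is a nonempty closed subvariety defined by any number of equations of degree at most \(d\), with \(d\geq1\).
\end{itemize}
There are at most \(d^nq^{\dim V}\) terms, and one hopes for a bound of size roughly \(q^{\dim V/2}\).

Two regimes are of interest. In the first, \(n\) is fixed and \(q\to\infty\). In the second, \(q\) is fixed and \(n\to\infty\); this is a finite field model for short character sums. A bound is useful in the second regime only if its constant grows at most exponentially with \(n\).
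\end{situation}

\begin{situation}\label{sit:history}
For an affine subspace \(V\) and \(\chi\neq1\), the P\'olya--Vinogradov method gives \(|S_V(\chi)|\leq q^{n/2}\), which is trivial when \(\dim V\leq n/2\). Katz \cite{Kat89} proved the bound \((n-1)q^{1/2}\) for a line \(\theta+\F_q\) with \(\F_q(\theta)=\F_{q^n}\), and Wan \cite{Wan97} treated general sums in one variable. In higher dimension, Reis \cite{Rei22} saves a factor of about \(q^{1/2}/n\) on affine subspaces satisfying a nondegeneracy condition. Sawin and Shusterman \cite{SS22,SS25} come close to square-root cancellation, for \(q\) large, on one special class of subspaces: the images of short intervals of \(\F_q[t]\).

Fu and Wan \cite[Introduction]{FW14} posed the problem in the following form. Let \(f_1,\dots,f_r,g\) be polynomials in \(m\) variables over an extension of \(\F_q\). They predicted that, under suitable hypotheses,
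\begin{equation}\label{eq:fuwan}
\Bigl|\sum_{x\in\F_q^m}\chi_1(f_1(x))\cdots\chi_r(f_r(x))\,\psi(g(x))\Bigr|\leq C\,q^{m/2},
\end{equation}
with \(C\) independent of \(q\). Their results cover \(m=1\).
\end{situation}

\begin{situation}[Character sum bounds]
We solve these problems for characters of large order. No smoothness, irreducibility or genericity is required of \(V\), and its dimension is unrestricted.
\end{situation}

\begin{theorem1}[\(\Leftarrow\) Theorem~\ref{thm:estimates}(1)]\label{thm1}
For all \(q\), \(n\), \(V\) and \(\chi\) as in \ref{sit:intro},
\[
|S_V(\chi)|\leq(d+2)^{16n}\cdot q^{\dim V/2}\cdot\Bigl(\frac{q^n-1}{\ord\chi}\Bigr)^{1/2}.
\]
\end{theorem1}

Subfields show that the last factor is needed in general (Example~\ref{ex:subfield}). When there are no intermediate fields, the order may be much smaller.

\begin{theorem1}[\(\Leftarrow\) Theorem~\ref{thm:estimates}(2)]\label{thm2}
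Suppose \(n\) is prime, and let \(\varepsilon>0\). If \(\chi^{q-1}\) has order at least \((d+2)^{7n/\varepsilon}\), then for every \(V\) as in \ref{sit:intro},
\[
|S_V(\chi)|\leq(d+2)^{8n}\cdot q^{(\dim V+1)/2+\varepsilon n}.
\]
\end{theorem1}

Take \(\varepsilon\leq1\) and fix \(q\geq(d+2)^{14/\varepsilon^2}\). Then Theorem~\ref{thm2} gives
\[
|S_V(\chi)|\leq q^{(\dim V+1)/2+2\varepsilon n}
\]
for all \(\chi\) outside an explicit set of at most \(q^{1+\varepsilon n}\) characters, and this set does not depend on \(V\). Thus the range of the P\'olya--Vinogradov bound is extended from subspaces with \(\dim V>n/2\) to varieties whose dimension is any fixed positive proportion of \(n\), with an almost optimal exponent.

With a larger threshold, still independent of \(q\), there is no loss in the exponent at all.

\begin{theorem1}[\(\Leftarrow\) Theorem~\ref{thm:estimates}(3)]\label{thm3}
Suppose \(n\) is prime. Let \(f\in\F_{q^n}[x_1,\dots,x_m]\) and \(g\in\F_q[x_1,\dots,x_m]\) have degree at most \(d\). Assume that the \(n\) conjugates of \(f\) define a quasi-finite map \(\A^m\to\A^n\). If both \(\chi^{q-1}\) and \(\chi|_{\F_q^\times}\) have order greater than \((d+2)^{6n(m+n)}\), then for every additive character \(\psi\) of \(\F_q\),
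\[
\Bigl|\sum_{x\in\F_q^m}\chi(f(x))\psi(g(x))\Bigr|\leq(d+2)^{4(m+n)}\cdot q^{m/2}.
\]
\end{theorem1}

\begin{remark}
\begin{enumerate}[wide]
\item In the main text \(\F_{q^n}\) is replaced by any finite \'etale \(\F_q\)-algebra. This yields \eqref{eq:fuwan} with several multiplicative characters, in extensions of any degree, and with \(\F_q^m\) replaced by a variety.
\item We prove nothing new about characters of small order, such as the quadratic character. In the generality of Theorem~\ref{thm:estimates}, an exponential lower bound on the order is necessary (Example~\ref{ex:threshold}). When \(n\to\infty\), our bounds are nontrivial only if \(q\) is large in terms of \(d\) and \(n/\dim V\). The numerical constants have not been optimized.
\end{enumerate}
\end{remark}

All three theorems come from one statement about perverse sheaves on the torus \(T=\Gm^n\). A Kummer sheaf \(\cL_\chi\) on \(T\) has a \emph{relation lattice} \(\Lambda_\chi\subseteq\Z^n\), consisting of the cocharacters along which it is trivial. For a perverse sheaf \(\cP\), let \(b(\cP)\) be the supremum of the Euler characteristics of its Artin--Schreier twists by polynomials of degree at most \(2\).

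\begin{theorem1}[\(\Leftarrow\) Theorem~\ref{thm:main}]\label{thm4}
Let \(\cP\) be a perverse \(\Ql\)-sheaf on \(\Gm^n\) over a finite field of characteristic \(p\), with Frobenius traces in \(\Q(\zeta_p)\). Let \(\chi\) have order prime to \(\ell\). If \(\HH^a_c(T;\cP\otimes\cL_\chi)\neq0\) for some \(a\geq1\), then \(\Lambda_\chi\) contains a lattice of rank at least \(a\) and covolume at most
\[
3^n\cdot b(\cP)\cdot(2+\log_2b(\cP)).
\]
\end{theorem1}

\begin{situation}[Organization]
Section~\ref{sec:howto} compares the available techniques with ours. Section~\ref{sec:prelim} gathers the results we quote, together with a Betti number bound. The Tropical Degeneration Lemma~\ref{lem:trop} is proved in Section~\ref{sec:trop}, and the height bound in Section~\ref{sec:main}. Section~\ref{sec:sums} contains the character sum estimates and an application to discrete logarithms. Section~\ref{sec:order} shows to what extent the hypotheses on the order are needed.
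\end{situation}

\section{How to obtain cancellation?}\label{sec:howto}

By Deligne's theorem on weights, cancellation follows from two inputs: vanishing of cohomology well above the middle degree, and a bound for the Betti numbers. The second input is standard. We review three ways of getting the first. The proofs begin in \ref{sit:conventions} and do not depend on this discussion.

\begin{method}[Fibering by curves \cite{Kat89,Wan97,FW14,Rei22}]
On a curve, the only group above the middle degree is \(\HH^2_c\), and it vanishes unless the sheaf is geometrically trivial. One can cover \(V\) by curves and add up the resulting bounds.

This needs little information about \(V\). However, it saves at most one factor \(q^{1/2}\), whatever the dimension of \(V\). The constant grows with \(n\), so nothing is left when \(q\) is fixed and \(n\to\infty\).
\end{method}

\begin{method}[Bounding the singular locus \cite{Kat02,SS22,SS25,Ma26}]
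Over \(\overline{\F}_q\), the sum \(S_V(\chi)\) comes from a rank one sheaf ramified along \(n\) hyperplane sections of \(V\). If these divisors and the divisor at infinity meet transversally outside a small set, vanishing cycles confine the cohomology to a few degrees. For the short intervals of \cite{SS22}, the required general position comes from Vandermonde determinants. Ma \cite{Ma26} proves homological vanishing theorems for sums built from discriminants and resultants, and obtains nearly square-root cancellation there outside a finite set of exceptional characters.

These arguments can reach characters of small order. They depend on the geometry of a specific family, and an arbitrary \(V\) offers no such geometry.
\end{method}

\begin{method}[Generic vanishing \cite{GL96,FFK21,BS26}]
For a perverse sheaf \(\cP\) on a torus, Gabber and Loeser showed that \(\HH^a_c(T;\cP\otimes\cL_\chi)\) vanishes for \(a\neq0\) and generic \(\chi\). By their work and that of Forey, Fres\'an and Kowalski, the exceptional characters lie in finitely many translates of subtori of the character space. These subtori are found using alterations, and making them effective is a difficulty raised in \cite[Remark~2.4]{FFK21}. Bah and Shuddhodan \cite{BS26} avoid it by counting. On a split torus of dimension \(n\), they show that \(O(q^{n-a})\) characters are exceptional in degree \(a\), with a constant depending only on \(n\) and the complexity of \(\cP\).

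Such results allow arbitrary singularities, but they do not say \emph{which} characters are exceptional. For \(a=\varepsilon n\), a count of this shape leaves room for \(q^{(1-\varepsilon)n}\) exceptions, far more than in Theorem~\ref{thm2}.
\end{method}

\begin{situation}[The method of this paper]
We locate the exceptional characters by degenerating the sheaf under the action of the torus. There are three steps.

First, we push the sheaf forward along the tropicalization map to \(\R^n\). Artin's vanishing theorem on the fibers shows that a class in degree \(a\) forces a degeneration which is invariant under a subtorus of dimension at least \(a\). This is a sheaf-theoretic form of the familiar invariance of initial degenerations in tropical geometry (see \cite{MS15}).

Second, we bound the height of that subtorus, and the order of \(\chi\) on it, by a single Euler characteristic. Euler characteristics of perverse sheaves on a torus can only drop under degeneration. This is a variant of the perverse degeneration lemma of Katz \cite{Kat03} and Wan--Zhang \cite{WZ25}, and it replaces resolution of singularities.

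Third, Frobenius acts on \(\Lambda_\chi\) through an isometry. By Stuhler's argument from reduction theory \cite{Stu76}, a dense sublattice produces a dense Frobenius-stable sublattice, and there are very few of those.
\end{situation}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation and conventions}

\begin{situation}\label{sit:conventions}
Let \(k\) be an algebraic closure of \(\F_p\), let \(\ell\neq p\) be a prime, and fix an isomorphism \(\Ql\simeq\mathbf{C}\). Varieties are over \(k\) unless another field is named, and cohomology is always geometric. Sheaves have coefficients in \(\Ql\). A \emph{mod \(\ell\)} sheaf has coefficients in a finite field of characteristic \(\ell\), which we enlarge whenever convenient.

For a constructible complex \(\cK\) on \(X\), put
\[
e(\cK)=\sum_a(-1)^a\dim\HH^a_c(X;\cK),\qquad B(X,\cK)=\sum_a\dim\HH^a_c(X;\cK).
\]
From now on \(\psi\) is a fixed nontrivial character of \(\F_p\), and \(\cL_\psi(h)\) is the Artin--Schreier sheaf of a function \(h\).

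A perverse sheaf \(\cP\) has a torsion-free integral model, whose reduction \(\overline{\cP}\) is a perverse mod \(\ell\) sheaf \cite[\S\S3.3, 4.0]{BBD82}. Reduction induces a homomorphism of Grothendieck groups which is independent of the models and preserves \(e\).
\end{situation}

\begin{situation}[Tori and lattices]\label{sit:tori}
Let \(T=\Gm^n\), and write \(\tau_y\) for translation by \(y\). The cocharacter lattice \(\Z^n\) carries its standard Euclidean structure. For a subgroup \(\Lambda\subseteq\Z^n\), let \(\det\Lambda\) be its covolume in its real span, with \(\det0=1\). By the Cauchy--Binet formula, \((\det\Lambda)^2\) is the sum of the squares of the maximal minors of a basis. In particular it is a positive integer. A subtorus \(S\) has a cocharacter lattice \(X_*(S)\), which is saturated in \(\Z^n\).

A \emph{Kummer sheaf} \(\cL_\chi\) is a lisse sheaf of rank one which is trivialized by \(x\mapsto x^N\) for some \(N\) prime to \(p\). Such sheaves are translation invariant. They correspond to homomorphisms from \(\Z^n\) to the prime-to-\(p\) part of \(\Q/\Z\), and the relation lattice \(\Lambda_\chi\) is the kernel. Therefore
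\begin{equation}\label{eq:index}
[X_*(S):X_*(S)\cap\Lambda_\chi]=\ord(\cL_\chi|_S).
\end{equation}
\end{situation}

\subsection*{Perverse sheaves on tori}

We use the following results. They remain valid over any algebraically closed extension of \(k\).

\begin{theorem}\label{thm:tori}
\begin{enumerate}[wide]
\item \textup{(Artin \cite[4.1.1, 4.1.2]{BBD82})} If \(f\) is affine, then \(Rf_*\) is right \(t\)-exact and \(Rf_!\) is left \(t\)-exact. The same holds mod \(\ell\).
\item \textup{(Deligne \cite{Ill81})} Tensoring with a lisse rank one sheaf of finite order prime to \(p\) does not change \(e\). The same holds mod \(\ell\).
\item \textup{(\cite[Corollaire~2.3.2]{GL96})} Given finitely many perverse sheaves \(\cP_i\) on \(T\), there is a Kummer sheaf \(\cL_\rho\) such that \(\HH^a_c(T;\cP_i\otimes\cL_\rho)=0\) for all \(i\) and all \(a\neq0\). In particular \(e(\cP_i)\geq0\).
\item \textup{(\cite[Th\'eor\`eme~5.1.1]{GL96})} If \(\cS\) is a simple perverse sheaf on \(T\) with \(e(\cS)=0\), then \(\cS\simeq\cL[1]\boxtimes\cS_1\) for some decomposition of tori \(T\simeq\Gm\times T_1\), some tame lisse sheaf \(\cL\) of rank one, and some simple perverse sheaf \(\cS_1\).
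\end{enumerate}
\end{theorem}

Let \(\phi\) be an isogeny of tori of degree prime to \(p\) (and to \(\ell\), in the mod \(\ell\) case). Then \(\phi_*\phi^*\cK\) is a sum of \(\deg\phi\) Kummer twists of \(\cK\), so
\begin{equation}\label{eq:isogeny}
e(\phi^*\cK)=\deg\phi\cdot e(\cK).
\end{equation}

\begin{lemma}\label{lem:split}
Let \(\cS\) be a simple perverse sheaf on \(T\) which admits a Weil structure over a finite field. Then there is a decomposition \(T=T'\times T''\) into subtori such that
\[
\cS\simeq\cL_\eta[\dim T']\boxtimes\cS'',
\]
where \(\cL_\eta\) is a Kummer sheaf on \(T'\), and \(\cS''\) is simple and perverse with \(e(\cS'')\geq1\).
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:tori}(4) repeatedly. The process stops at the latest when \(T''\) is a point, and it gives the decomposition with \(\cL_\eta\) tame of rank one. If the finite field has \(Q\) elements, then \(\cS\) is isomorphic to its pullback by \(x\mapsto x^Q\). Restricting to a coset of \(T'\) in the support gives \(\cL_\eta^{\otimes Q}\simeq\cL_\eta\). So \(\cL_\eta\) is a Kummer sheaf.
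\end{proof}

\begin{lemma}\label{lem:stabilizer}
Let \(\cU\) be an absolutely simple perverse mod \(\ell\) sheaf on a torus, with \(e(\cU)\neq0\). If \(S\) is a subtorus and \(\tau_y^*\cU\simeq\cU\) for all \(y\in S(k)\), then \(S\) is trivial.
\end{lemma}

\begin{proof}
Otherwise \(S(k)\) contains an element \(y\) of order \(N>|e(\cU)|\), with \(N\) prime to \(p\ell\). The \(N\)th iterate of an isomorphism \(\tau_y^*\cU\simeq\cU\) is a scalar. After enlarging the coefficients and rescaling, this scalar is \(1\). Then \(\cU\) descends along the quotient by \(\langle y\rangle\), and \(N\) divides \(e(\cU)\) by \eqref{eq:isogeny}. This is impossible.
\end{proof}

\subsection*{Rational sheaves}

The \emph{trace function} \(t_{\cK}\) of a complex over a finite field is the collection of its Frobenius traces at the points over all finite extensions. We call \(\cK\) \emph{rational} if \(t_{\cK}\) takes values in \(\Q(\zeta_p)\).

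\begin{theorem}\label{thm:companions}
Consider varieties over a finite field.
\begin{enumerate}
\item \textup{(\cite[1.1.2]{Lau87})} The trace functions of the simple perverse Weil sheaves on a variety are linearly independent over \(\Z\).
\item \textup{(Lafforgue, Drinfeld, Gabber; see \cite{Zhe19})} For every field automorphism \(\sigma\) of \(\Ql\) and every simple perverse Weil sheaf \(\cS\), there is a simple perverse Weil sheaf \(\cS^\sigma\) with trace function \(\sigma\circ t_{\cS}\).
\item \textup{(Gabber \cite[Theorem~2]{Fuj02})} The six operations preserve rationality.
\end{enumerate}
\end{theorem}

\begin{situation}\label{sit:permute}
Two consequences will be needed. First, \(e(\cS^\sigma)=e(\cS)\), because the Euler characteristic is minus the degree of the \(L\)-function. Second, suppose \(\cK\) is rational, and write its class in the Grothendieck group as \(\sum n_i[\cS_i]\), with the \(\cS_i\) simple, perverse and distinct, and all \(n_i\neq0\). Then every \(\sigma\) fixing \(\zeta_p\) permutes the \(\cS_i\).
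\end{situation}

\subsection*{Betti numbers}

We need a bound which is only exponential in the number of Kummer variables. It is proved by Katz's Euler characteristic method \cite{Kat01}; the inequality \eqref{eq:katz} is the form of that method given in \cite[\S7]{PZZ26}.

\begin{lemma}\label{lem:betti}
Let \(m,n,d\geq1\). Let \(X\subseteq\A^m\times T\) be closed and defined by polynomials of degree at most \(d\) in the \(m+n\) coordinates. Then for every polynomial \(h\) of degree at most \(d+1\) and every Kummer sheaf \(\cL_\rho\) on \(T\),
\[
B(X,\cL_\psi(h)\otimes\cL_\rho)\leq(d+2)^{4(m+n)}.
\]
\end{lemma}

\begin{proof}
As a set, \(X\) is defined by \(r=m+n+1\) general linear combinations \(F_1,\dots,F_r\) of its equations. Put
\[
G=h+\sum y_iF_i,\qquad W=\A^r\times\A^m\times T,\qquad M=\dim W=2m+2n+1.
\]
Integrating out the variables \(y_i\) shows that the number to be bounded is \(B(W,\cL)\), where \(\cL=\cL_\psi(G)\otimes\cL_\rho\).

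Choose a general flag of affine subspaces \(L_j\subseteq\A^M\) of codimension \(j\). Let \(W_j=W\cap L_j\), let \(h_j^a=\dim\HH_c^{M-j+a}(W_j;\cL)\), and let \(e_j=\sum_a(-1)^ah_j^a\), with \(e_{M+1}=0\). By Artin's theorem, \(h_j^a=0\) for \(a<0\). By Deligne's weak Lefschetz theorem \cite[Corollary~A.5]{Kat93} and duality, \(h_j^{a+1}\leq h_{j+1}^a\) for \(a\geq0\), with equality for \(a\geq1\). Hence
\begin{equation}\label{eq:katz}
h_0^j\leq h_j^0\leq e_j+e_{j+1}.
\end{equation}

To bound \(e_j\) we may drop \(\cL_\rho\), by Theorem~\ref{thm:tori}(2). For a polynomial of degree at most \(d+1\), the Artin--Schreier sheaf on \(\Gm^u\) has \(|e|\leq(d+1)^u\) \cite{Bom66,AS87}. Summing over the coordinate strata gives \(|e|\leq(d+2)^u\) on \(\A^u\). Since \(W_j\) is the complement of \(n\) hyperplanes in \(L_j\), inclusion and exclusion gives \(|e_j|\leq2^n(d+2)^{M-j}\). By \eqref{eq:katz},
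\[
B(W,\cL)\leq2\sum_j|e_j|\leq3\cdot2^n(d+2)^M\leq(d+2)^{2m+3n+2}\leq(d+2)^{4(m+n)}.\qedhere
\]
\end{proof}

\section{The tropical degeneration lemma}\label{sec:trop}

\begin{definition}
An \emph{arc} consists of a smooth connected curve \(C\), a point \(0\in C(k)\), and a morphism \(\gamma\colon C^\circ=C\setminus\{0\}\to T\). For a perverse sheaf \(\cP\) on \(T\), let \(\cP_\gamma\) be its pullback under
\[
T\times C^\circ\to T,\qquad(x,c)\mapsto\gamma(c)x.
\]
The \emph{degeneration} \(\Psi_\gamma\cP\) is the complex of nearby cycles of \(\cP_\gamma\) at \(0\). It is a perverse sheaf on \(T\) \cite[\S4]{Ill94}. The same definition applies mod \(\ell\).
\end{definition}

Degeneration commutes with Kummer twists and with reduction mod \(\ell\). It does not change if \(C\) is shrunk around \(0\) or replaced by a finite cover.

\begin{lemma}[Tropical Degeneration Lemma]\label{lem:trop}
Let \(\cM\) be a perverse mod \(\ell\) sheaf on \(T\) with \(\HH^a_c(T;\cM)\neq0\), where \(a\geq1\). Then there are an arc \(\gamma\) and a subtorus \(S\subseteq T\) of dimension at least \(a\) such that
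\begin{enumerate}
\item \(R\Gamma(T;\Psi_\gamma\cM)\neq0\), and
\item \(\tau_y^*\Psi_\gamma\cM\simeq\Psi_\gamma\cM\) for all \(y\in S(k)\).
\end{enumerate}
\end{lemma}

The degeneration will first be found in a possibly irrational direction, and then replaced by an arc. We prepare for this with three lemmas.

\begin{situation}\label{sit:hahn}
Let \(K=k((t^{\R}))\) be the field of Hahn series. It is complete and algebraically closed, with value group \(\R\) and residue field \(k\). Let \(O\) be its valuation ring, and let \(j\colon T_K\to T_O\) and \(i\colon T\to T_O\) be the two fibers. For \(v\in\R^n\), put \(t^v=(t^{v_1},\dots,t^{v_n})\in T(K)\) and
\[
\Psi_v\cM=i^*Rj_*\,\tau_{t^v}^*\cM_K.
\]
Let \(T_v\subseteq T\) be the subtorus with character group \(\Z^n/\{u:u\cdot v=0\}\). Its dimension is that of the smallest rational subspace of \(\R^n\) containing \(v\).
\end{situation}

\begin{lemma}\label{lem:invariant}
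We have \(\tau_y^*\Psi_v\cM\simeq\Psi_v\cM\) for all \(y\in T_v(k)\).
\end{lemma}

\begin{proof}
The character group of \(T_v\) embeds in \(\R\) by \(u\mapsto u\cdot v\). Since \(k^\times\) is divisible, \(y\) extends to a homomorphism \(\lambda\colon\R\to k^\times\). The rule
\[
\sum c_rt^r\longmapsto\sum c_r\lambda(r)t^r
\]
defines a \(k\)-automorphism of \(K\). It preserves \(O\), acts trivially on the residue field, and sends \(t^v\) to \(yt^v\). The induced automorphism of \(T_O\) is thus the identity on the special fiber, and it carries \(\tau_{t^v}^*\cM_K\) to \(\tau_y^*\tau_{t^v}^*\cM_K\). Now apply \(i^*Rj_*\).
\end{proof}

\begin{lemma}\label{lem:arc}
For each \(v\) there is an arc \(\gamma\) with \(\Psi_v\cM\simeq\Psi_\gamma\cM\). In particular, \(\Psi_v\cM\) is perverse.
\end{lemma}

\begin{proof}
We use two results from Hansen--Scholze \cite[Theorem~1.7, Proposition~1.8]{HS23}. Over a valuation ring with algebraically closed fraction field, \(Rj_*\) takes constructible complexes to constructible, universally locally acyclic ones. With finite coefficients, the category of such complexes commutes with filtered colimits of base rings.

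Consequently \(Rj_*\tau_{t^v}^*\cM_K\) comes from a universally locally acyclic complex \(\widetilde{\cM}\) on \(T\times Y\) over \(Y\), where \(Y\) is the spectrum of a finitely generated \(k\)-subalgebra of \(O\). The field \(K\) is the union of the rings obtained from such subalgebras by inverting one nonzero element. After enlarging the subalgebra, we may therefore assume that there is a dense open \(Y^\circ\subseteq Y\) with the following two properties. The point \(t^v\) comes from a morphism \(\gamma\colon Y^\circ\to T\). The restriction of \(\widetilde{\cM}\) to \(T\times Y^\circ\) is the pullback of \(\cM\) under \((x,c)\mapsto\gamma(c)x\).

Let \(y_0\in Y(k)\) be the image of the closed point of \(\operatorname{Spec}O\). The fiber of \(\widetilde{\cM}\) at \(y_0\) is \(\Psi_v\cM\). As \(Y\) is integral, there is a morphism \((C,0)\to(Y,y_0)\) from a smooth connected curve which sends \(C^\circ\) into \(Y^\circ\). The pullback of \(\widetilde{\cM}\) is locally acyclic over \(C\), so its nearby cycles at \(0\) agree with its fiber at \(0\).
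\end{proof}

\begin{lemma}\label{lem:dimension}
Let \(Z\subseteq\R^n\) be a countable union of linear subspaces of dimension less than \(a\). Let \(\mathcal{F}\) be a sheaf of vector spaces on \(\R^n\) whose stalks vanish outside \(Z\). Then \(\HH^u_c(\R^n;\mathcal{F})=0\) for \(u\geq a\).
\end{lemma}

\begin{proof}
Cohomology with compact supports commutes with filtered colimits. By d\'evissage, we may thus assume that \(\mathcal{F}\) is generated by one section over an open set. It is then the extension by zero of the constant sheaf of rank one on a locally closed subset \(Z'\subseteq\R^n\), and \(Z'\subseteq Z\). The space \(Z'\) is locally compact and metrizable, and it is a countable union of closed subsets of covering dimension less than \(a\). By the countable sum theorem \cite[\S1.5]{Eng78}, its covering dimension is less than \(a\). This bounds its cohomological dimension \cite[\S II.16]{Bre97}.
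\end{proof}

\begin{proof}[Proof of the Tropical Degeneration Lemma~\ref{lem:trop}]
Let \(T_K^{\mathrm{an}}\) be the Berkovich analytification. The map
\[
\trop\colon|T_K^{\mathrm{an}}|\to\R^n,
\]
which records the valuations of the coordinates, is continuous and proper. Let \(\mathcal{G}\) be the derived direct image of \(\cM_K^{\mathrm{an}}\) from the \'etale site of \(T_K^{\mathrm{an}}\) to \(\R^n\). Berkovich's comparison theorem for compact supports and the Leray spectral sequence \cite[\S\S5.2, 7.1]{Ber93} give
\begin{equation}\label{eq:leray}
\HH^u_c(\R^n;\mathcal{H}^{u'}\mathcal{G})\Longrightarrow\HH_c^{u+u'}(T_K;\cM_K)=\HH_c^{u+u'}(T;\cM).
\end{equation}

The fiber \(\trop^{-1}(v)\) is an affinoid domain. By properness, the preimages of the neighborhoods of \(v\) are cofinal among its neighborhoods. So its \'etale cohomology is the stalk \(\mathcal{G}_v\) \cite[\S4.3]{Ber93}. This affinoid is the translate by \(t^v\) of the generic fiber of the formal completion of \(T_O\). Formal nearby cycles compute the cohomology of the generic fiber, and they agree with algebraic nearby cycles \cite[\S\S4--5]{Ber94}. Hence
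\[
\mathcal{G}_v\simeq R\Gamma(T;\Psi_v\cM).
\]
By Lemma~\ref{lem:arc} and Artin's theorem, \(\mathcal{H}^{u'}\mathcal{G}=0\) for \(u'>0\).

Since \(\HH^a_c(T;\cM)\neq0\), it follows from \eqref{eq:leray} that \(\HH^u_c(\R^n;\mathcal{H}^{u'}\mathcal{G})\neq0\) for some \(u\geq a\) and some \(u'\). Apply Lemma~\ref{lem:dimension} to the union of all rational subspaces of dimension less than \(a\). We find \(v\) with \(\mathcal{G}_v\neq0\) and \(\dim T_v\geq a\). Lemmas~\ref{lem:invariant} and~\ref{lem:arc} now give the assertion, with \(S=T_v\).
\end{proof}

\section{Heights of cohomology jumps}\label{sec:main}

\begin{situation}[Setup]\label{sit:setup}
In this section \(\cP\) is a rational perverse sheaf on the split torus \(\Gm^n\) over a finite field. We enlarge that field freely. Put
\[
b(\cP)=\sup\bigl\{e(\cP\otimes\cL_\psi(h)):h\in k[x_1,\dots,x_n],\ \deg h\leq2\bigr\}.
\]
\end{situation}

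\begin{theorem}\label{thm:main}
Let \(\cL_\chi\) be a Kummer sheaf of order prime to \(\ell\). Suppose \(\HH^a_c(T;\cP\otimes\cL_\chi)\neq0\) for some \(a\geq1\). Then \(b(\cP)\geq1\), and there is a subtorus \(T'\) of dimension at least \(a\) such that
\[
\det(X_*(T')\cap\Lambda_\chi)\leq3^n\cdot b(\cP)\cdot(2+\log_2b(\cP)).
\]
\end{theorem}

The proof occupies \ref{sit:proof1} and \ref{sit:proof2}. Before that, we establish two properties of degenerations and a way of measuring the height of a subtorus.

Every arc \(\gamma\) is defined over a finite field. By Grothendieck's local monodromy theorem, we may replace \(C\) by a finite cover so that the inertia group \(I\) at \(0\) acts unipotently on \(\Psi_\gamma\cP\). We always do so, and write \(\mathrm{N}\) for the logarithm of monodromy. In the next two proofs, \(j\) and \(i\) denote the inclusions of \(C^\circ\) and \(0\) in \(C\), and also their products with \(T\).

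\begin{lemma}\label{lem:rational}
For any arc \(\gamma\), the degeneration \(\Psi_\gamma\cP\) is a rational perverse Weil sheaf.
\end{lemma}

\begin{proof}
A lift of Frobenius to the decomposition group at \(0\) gives a Weil structure. The stalks of \(i^*Rj_*\cP_\gamma\) are the \(I\)-cohomology of those of \(\Psi_\gamma\cP\). For a unipotent representation \(W\), this cohomology is computed by \(\mathrm{N}\colon W\to W(-1)\). So at a point over a field with \(Q\) elements,
\[
t_{i^*Rj_*\cP_\gamma}=(1-Q)\cdot t_{\Psi_\gamma\cP}.
\]
The left side lies in \(\Q(\zeta_p)\) by Theorem~\ref{thm:companions}(3).
\end{proof}

\begin{lemma}[cf.~\cite{Kat03}, {\cite[Lemma~3.1]{WZ25}}]\label{lem:drop}
Let \(\gamma\) be an arc and \(\cA\) a lisse sheaf on \(T\). Then for general \(c\in C^\circ(k)\),
\[
e(\Psi_\gamma\cP\otimes\cA)\leq e(\tau_{\gamma(c)}^*\cP\otimes\cA).
\]
\end{lemma}

\begin{proof}
Let \(\cN=\cP_\gamma\otimes\cA\). Its nearby cycles are \(\Psi\cN=\Psi_\gamma\cP\otimes\cA\). By Theorem~\ref{thm:tori}(2) and (3), we may twist \(\cA\) so that \(\Psi\cN\) and the geometric generic fiber of \(\cN\) have compactly supported cohomology only in degree \(0\). Let \(f\colon T\times C\to C\) be the projection. After shrinking \(C\), the complex \(\mathcal{R}=Rf_!\cN\) is a lisse sheaf on \(C^\circ\). We must show that
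\[
\dim\HH^0_c(T;\Psi\cN)\leq\rk\mathcal{R}.
\]

We use Beilinson's description of nearby cycles \cite{Bei87}. Shrinking \(C\) again, let \(\mathcal{J}\) be a lisse sheaf on \(C^\circ\) whose monodromy at \(0\) is a single unipotent Jordan block of size \(r\), where \(\mathrm{N}^r=0\) on \(\Psi\cN\). The kernel of the map of perverse sheaves
\[
j_!(\cN\otimes\mathcal{J})[1]\to Rj_*(\cN\otimes\mathcal{J})[1]
\]
is \(i_*\) of the \(I\)-invariants of \(\Psi(\cN\otimes\mathcal{J})\). These invariants are isomorphic to \(\ker\mathrm{N}^r=\Psi\cN\). Thus \(i_*\Psi\cN\) is a subobject of \(j_!(\cN\otimes\mathcal{J})[1]\).

As \(f\) is affine, \(\pH^0Rf_!\) is left exact on perverse sheaves. We obtain an injection
\[
i_*\HH^0_c(T;\Psi\cN)\hookrightarrow j_!(\mathcal{R}\otimes\mathcal{J})[1].
\]
A subobject supported at \(0\) maps to zero in \(Rj_*(\mathcal{R}\otimes\mathcal{J})[1]\). Its dimension is therefore at most that of \((\mathcal{R}\otimes\mathcal{J})^I=\operatorname{Hom}_I(\mathcal{J}^\vee,\mathcal{R})\). This is at most \(\rk\mathcal{R}\), since \(\mathcal{J}^\vee\) is a cyclic \(I\)-module.
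\end{proof}

Euler characteristics do not detect inseparable degrees. For this reason we need a \emph{separable} projection of a subtorus whose degree is comparable to its height.

\begin{lemma}\label{lem:test}
Let \(T=T'\times T''\) with \(s=\dim T'\geq1\). There are a polynomial \(h\) of degree at most \(2\) and a positive integer \(D\geq3^{-n}\det X_*(T')\) such that
\[
e\bigl((\cL_\eta[s]\boxtimes\cK)\otimes\cL_\psi(h)\bigr)=D\cdot e(\cK)
\]
for every Kummer sheaf \(\cL_\eta\) on \(T'\) and every constructible complex \(\cK\) on \(T''\).
\end{lemma}

\begin{proof}
Fix a basis of \(X_*(T')\). For characters \(m_1,\dots,m_s\in\Z^n\), let \(\omega(m_1,\dots,m_s)\) be the determinant of their pairings with this basis. Choose standard basis vectors \(u_1,\dots,u_s\) for which \(H=|\omega(u_1,\dots,u_s)|\) is maximal. Then \(\det X_*(T')\leq2^{n/2}H\). Since \(X_*(T')\) is saturated, there are also standard basis vectors \(u'_1,\dots,u'_s\) with \(p\nmid\omega(u'_1,\dots,u'_s)\).

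We choose \(m_r\in\{u_r,u_r',u_r+u_r'\}\) for \(r=1,\dots,s\) in turn, so that
\[
p\nmid\omega(m_1,\dots,m_r,u'_{r+1},\dots,u'_s),\qquad|\omega(m_1,\dots,m_r,u_{r+1},\dots,u_s)|\geq2^{-r}H.
\]
To see that this is possible, note that both expressions are linear in \(m_r\), and that each of the three candidates is a sum or difference of the other two. The first condition holds for \(u'_r\), so it fails for at most one candidate. The second expression has absolute value at least \(2^{1-r}H\) for \(u_r\), so the second condition also fails for at most one candidate. Hence some candidate satisfies both.

Let \(D=|\omega(m_1,\dots,m_s)|\) and \(h=x^{m_1}+\dots+x^{m_s}\). Then \(\deg h\leq2\), \(p\nmid D\), and
\[
D\geq2^{-3n/2}\det X_*(T')\geq3^{-n}\det X_*(T').
\]
The map \(\phi=(x^{m_1},\dots,x^{m_s},\mathrm{pr}_{T''})\colon T\to\Gm^s\times T''\) is an isogeny of degree \(D\). Up to a Kummer twist, the complex in the statement is
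\[
\phi^*\bigl(\cL_\psi(z_1+\dots+z_s)[s]\boxtimes\cK\bigr).
\]
On \(\Gm\) we have \(e(\cL_\psi(z)[1])=1\). The lemma follows from \eqref{eq:isogeny} and the K\"unneth formula.
\end{proof}

\begin{situation}[Proof of Theorem~\ref{thm:main}: finding the subtorus]\label{sit:proof1}
By the universal coefficient theorem, \(\HH^a_c(T;\overline{\cP}\otimes\overline{\cL}_\chi)\neq0\). Let \(\gamma\) and \(S\) be given by Lemma~\ref{lem:trop} for this sheaf. Put \(\Phi=\Psi_\gamma\cP\) and \(\overline{\Phi}=\Psi_\gamma\overline{\cP}\). Then
\[
R\Gamma(T;\overline{\Phi}\otimes\overline{\cL}_\chi)\neq0,
\]
and \(S(k)\) preserves the isomorphism class of \(\overline{\Phi}\). The group \(S(k)\) is divisible, so it acts trivially on any finite set. It therefore preserves the class of each composition factor of \(\overline{\Phi}\).

The composition factors of \(\overline{\Phi}\) are those of the reductions of the composition factors of \(\Phi\). So \(\Phi\) has a composition factor \(\cS\) such that some composition factor of \(\overline{\cS}\otimes\overline{\cL}_\chi\) has nonzero cohomology. Using Lemma~\ref{lem:split}, write
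\[
T=T'\times T'',\qquad\cS=\cL_\eta[s]\boxtimes\cS'',\qquad s=\dim T',\qquad e(\cS'')\geq1.
\]
The composition factors of \(\overline{\cS}\) are the sheaves \(\overline{\cL}_\eta[s]\boxtimes\cU\), where \(\cU\) runs through those of \(\overline{\cS''}\).

At least one such \(\cU\) has \(e(\cU)\neq0\). Its class is preserved by the image of \(S(k)\) in \(T''(k)\). By Lemma~\ref{lem:stabilizer}, the image of \(S\) in \(T''\) is trivial. Hence \(S\subseteq T'\) and
\[
s\geq a.
\]

Next, a nontrivial mod \(\ell\) Kummer sheaf on a torus has no cohomology. By the K\"unneth formula and the choice of \(\cS\), the reduction of \(\cL_\eta\otimes\cL_\chi|_{T'}\) must be trivial. So this sheaf has order a power of \(\ell\). As \(\ord\cL_\chi\) is prime to \(\ell\), we conclude that
\begin{equation}\label{eq:divides}
N':=\ord(\cL_\chi|_{T'})\quad\text{divides}\quad\ord\cL_\eta.
\end{equation}
\end{situation}

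\begin{situation}[Proof of Theorem~\ref{thm:main}: bounding the height]\label{sit:proof2}
Enlarge the finite field so that the composition factors of the Weil sheaf \(\Phi\) are geometrically simple, and so that \(\cL_\eta\) comes from a character \(\eta\) of the rational points of \(T'\). Give \(\cS''\) the Weil structure obtained by restricting \(\cS\) to \(\{1\}\times T''\). Two Weil structures on a simple perverse sheaf differ by a scalar, so \(\cS=\cL_\eta[s]\boxtimes\cS''\) as Weil sheaves.

By Lemma~\ref{lem:rational} and \ref{sit:permute}, for each automorphism \(\sigma\) of \(\Ql\) fixing \(\zeta_p\), the sheaf
\[
\cS^\sigma=\cL_{\sigma\circ\eta}[s]\boxtimes(\cS'')^\sigma
\]
is a composition factor of \(\Phi\), and \(e((\cS'')^\sigma)\geq1\). The order of \(\eta\) is prime to \(p\). Hence \(\sigma\circ\eta\) takes \(\varphi(\ord\eta)\) values, where \(\varphi\) is Euler's function. Different values give non-isomorphic sheaves. By \eqref{eq:divides}, we have found at least \(\varphi(N')\) distinct composition factors.

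Take \(h\) and \(D\) from Lemma~\ref{lem:test}. Each of these factors contributes at least \(D\) to \(e(\Phi\otimes\cL_\psi(h))\). All the other factors contribute nonnegatively, by Theorem~\ref{thm:tori}(3). With Lemma~\ref{lem:drop}, we get
\[
\varphi(N')\cdot D\leq e(\Phi\otimes\cL_\psi(h))\leq e(\tau_{\gamma(c)}^*\cP\otimes\cL_\psi(h))\leq b(\cP).
\]
The last inequality holds because a translate of \(h\) again has degree at most \(2\). In particular \(1\leq\varphi(N')\leq b(\cP)\).

If \(N'\) has \(r\) distinct prime factors, then \(N'/\varphi(N')\leq r+1\) and \(\varphi(N')\geq2^{r-1}\). Thus \(N'/\varphi(N')\leq2+\log_2b(\cP)\). By \eqref{eq:index},
\[
\det(X_*(T')\cap\Lambda_\chi)=N'\det X_*(T')\leq3^nN'D\leq3^n\,b(\cP)\,(2+\log_2b(\cP)).
\]
This proves Theorem~\ref{thm:main}.\qed
\end{situation}

\section{Character sum estimates}\label{sec:sums}

\begin{situation}[Setup]\label{sit:sums}
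Fix integers \(m,n,d\geq1\), and put \(\Delta=(d+2)^{m+n}\). We are given
\begin{itemize}
\item a finite \'etale \(\F_q\)-algebra \(A\) of dimension \(n\), and a character \(\chi\) of \(A^\times\), extended by zero to \(A\);
\item a closed subvariety \(V\subseteq\A^m_{\F_q}\) defined by equations of degree at most \(d\);
\item polynomials \(f\in A[x_1,\dots,x_m]\) and \(g\in\F_q[x_1,\dots,x_m]\) of degree at most \(d\).
\end{itemize}
The sum to be estimated is
\[
S(\chi)=\sum_{x\in V(\F_q)}\chi(f(x))\,\psi\bigl(\operatorname{Tr}_{\F_q/\F_p}g(x)\bigr).
\]
The sums in \eqref{eq:fuwan} are of this form, with \(A\) a product of \(r\) fields.

Let \(T_0=\operatorname{Res}_{A/\F_q}\Gm\). The \(n\) homomorphisms \(A\to k\) identify its base change to \(k\) with \(T=\Gm^n\). Let \(X\subseteq V\) be the open subset on which \(f\) is invertible. We may assume \(X\) is nonempty. View \(f\) as a morphism \(X\to T_0\), and put
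\[
w=\dim(X\times_{T_0}X).
\]
If \(f\) is quasi-finite, then \(w=\dim X\leq\dim V\).

Choose \(\ell\) prime to \(p\cdot|A^\times|\). The Lang isogeny attaches to \(\chi\) a sheaf \(\cL_\chi\) on \(T_0\), whose trace function on \(T_0(\F_q)=A^\times\) is \(\chi\). Geometrically it is a Kummer sheaf. Let \(s(\chi)\geq0\) be the largest rank of a subgroup \(\Lambda\subseteq\Lambda_\chi\) with \(\det\Lambda\leq\Delta^6\).
\end{situation}

\begin{theorem}\label{thm:master}
In the situation of \ref{sit:sums}, we have \(|S(\chi)|\leq\Delta^4\cdot q^{(w+s(\chi))/2}\).
\end{theorem}

\begin{proof}
The complex \(\cK=Rf_!\cL_\psi(g)\) on \(T_0\) is rational. It is mixed of weights at most \(0\) \cite[3.3.1]{Del80}. Over the support of \(\mathcal{H}^u\cK\), the fibers of \(f\) have dimension at least \(u/2\), so this support has dimension at most \(w-u\). Hence \(\pH^u\cK=0\) for \(u>w\). By \cite[5.3.1, 5.4.1]{BBD82}, every composition factor of every \(\pH^u\cK\) has weight at most \(w\).

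Write \([\cK]=\sum n_i[\cS_i]\) as in \ref{sit:permute}, and put \(\cP=\bigoplus\cS_i\). The automorphisms fixing \(\zeta_p\) permute the \(\cS_i\), so \(\cP\) is rational. Each \(\cS_i\) is a composition factor of some \(\pH^u\cK\).

We claim that \(b(\cP)\leq\Delta^4\). Let \(\deg h\leq2\). Choose \(\cL_\rho\) as in Theorem~\ref{thm:tori}(3) for all the sheaves \(\pH^u\cK\otimes\cL_\psi(h)\). The perverse spectral sequence for \(\cK\otimes\cL_\psi(h)\otimes\cL_\rho\) then degenerates, and
\[
e(\cP\otimes\cL_\psi(h))\leq\sum_ue(\pH^u\cK\otimes\cL_\psi(h))=B(X,\cL_\psi(g+h)\otimes\cL_\rho).
\]
Here \(X\) is embedded in \(\A^m\times T\) as the graph of \(f\), which is closed and defined in degree at most \(d\). The claim follows from Lemma~\ref{lem:betti}.

We have \(3^n\leq\Delta/3\) and \(2+4\log_2\Delta\leq3\Delta\). So the bound in Theorem~\ref{thm:main} is at most \(\Delta^6\), and
\[
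\HH^a_c(T;\cP\otimes\cL_\chi)=0\qquad\text{for }a>s(\chi).
\]
Consequently every Frobenius eigenvalue on \(\HH^*_c(T;\cS_i\otimes\cL_\chi)\) has absolute value at most \(q^{(w+s(\chi))/2}\).

Write the virtual Frobenius module \(R\Gamma_c(T;\cK\otimes\cL_\chi)\) as \(\sum c_\alpha[\alpha]\), with distinct eigenvalues \(\alpha\) and nonzero integers \(c_\alpha\). Since \([\cK]=\sum n_i[\cS_i]\), each \(\alpha\) satisfies the bound just obtained. Lemma~\ref{lem:betti} gives \(\sum|c_\alpha|\leq\Delta^4\), and the trace formula gives \(S(\chi)=\sum c_\alpha\alpha\).
\end{proof}

It remains to bound \(s(\chi)\), and this is a question about lattices. For a nontrivial \(\F_q\)-subtorus \(S_0\subseteq T_0\), define
\[
\kappa(\chi,S_0)=\min_{S_1}\ \ord\bigl(\chi|_{S_1(\F_q)}\bigr)^{1/\dim S_1},
\]
where \(S_1\) runs over the nontrivial \(\F_q\)-subtori of \(S_0\).

\begin{lemma}\label{lem:lattice}
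Let \(\Lambda\subseteq\Lambda_\chi\) be a subgroup of rank \(s\).
\begin{enumerate}
\item We have \(\det\Lambda\geq(q-1)^s\cdot\ord\chi/|A^\times|\).
\item If \(\Lambda\subseteq X_*(S_0)\), then \(\det\Lambda\geq\kappa(\chi,S_0)^s\).
\end{enumerate}
\end{lemma}

\begin{proof}
The Frobenius endomorphism of \(T_0\) acts on \(\Z^n\) as \(q\pi\), where \(\pi\) is a permutation matrix. The \(\F_q\)-subtori correspond to the saturated \(\pi\)-stable subgroups. The Lang cover of such a subtorus \(S_1\) is geometrically connected, so
\begin{equation}\label{eq:lang}
\ord(\cL_\chi|_{S_1})=\ord\bigl(\chi|_{S_1(\F_q)}\bigr).
\end{equation}
The Lang isogeny of \(T_0\) has degree \(|A^\times|\) and trivializes \(\cL_\chi\). Therefore \(\Lambda_\chi\) contains \(\Lambda_0=(q\pi-1)\Z^n\), with index \(|A^\times|/\ord\chi\). In particular \(q\pi\) preserves \(\Lambda_\chi\). So does \(\pi\), because \(q\) is prime to the index of \(\Lambda_\chi\) in \(\Z^n\).

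(1) Write \(\Lambda\cap\Lambda_0=(q\pi-1)\Lambda_1\) with \(\Lambda_1\subseteq\Z^n\). The map \(q\pi-1\) multiplies all lengths by at least \(q-1\). Hence
\[
(q-1)^s\leq(q-1)^s\det\Lambda_1\leq\det(\Lambda\cap\Lambda_0)\leq[\Lambda_\chi:\Lambda_0]\cdot\det\Lambda.
\]

(2) Let \(\mu\) be the minimum of \((\det L)^{1/\rk L}\) over the nonzero subgroups \(L\) of \(X_*(S_0)\cap\Lambda_\chi\). It is attained, as \((\det L)^2\) is an integer. By the inequality
\[
\det(L+L')\cdot\det(L\cap L')\leq\det L\cdot\det L'
\]
of \cite{Stu76}, a sum of two minimizers is a minimizer. Since \(\pi\) is an isometry of finite order, summing the translates of one minimizer produces a \(\pi\)-stable minimizer \(L\). Its saturation in \(\Z^n\) is \(X_*(S_1)\) for an \(\F_q\)-subtorus \(S_1\subseteq S_0\). By \eqref{eq:index} and \eqref{eq:lang},
\[
\mu^{\dim S_1}=\det L\geq\det(X_*(S_1)\cap\Lambda_\chi)\geq\ord\bigl(\chi|_{S_1(\F_q)}\bigr).
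\]
Thus \(\mu\geq\kappa(\chi,S_0)\).
\end{proof}

\begin{theorem}\label{thm:estimates}
In the situation of \ref{sit:sums}, the following hold.
\begin{enumerate}
\item For every \(\chi\),
\[
|S(\chi)|\leq\Delta^8\cdot q^{w/2}\cdot\bigl(|A^\times|/\ord\chi\bigr)^{1/2}.
\]
\item If \(A=\F_{q^n}\) with \(n\) prime, and \(N=\ord(\chi^{q-1})>1\), then
\[
|S(\chi)|\leq\Delta^4\cdot q^{\frac{w+1}{2}+\frac{7n\log\Delta}{2\log N}}.
\]
\item If \(\kappa(\chi,T_0)>\Delta^6\), then \(|S(\chi)|\leq\Delta^4\cdot q^{w/2}\).
\end{enumerate}
\end{theorem}

\begin{proof}
Let \(\Lambda\subseteq\Lambda_\chi\) have rank \(s=s(\chi)\) and \(\det\Lambda\leq\Delta^6\). In each case we bound \(s\) and apply Theorem~\ref{thm:master}.

(1) Lemma~\ref{lem:lattice}(1) gives \(q^s\leq2^n(q-1)^s\leq\Delta^7|A^\times|/\ord\chi\).

(2) Let \(S_0\) be the norm one torus, so that \(X_*(S_0)=\{u\in\Z^n:\sum u_i=0\}\). Here \(\pi\) is a cycle of prime length \(n\), so \(X_*(S_0)\otimes\Q\) is irreducible. Moreover \(S_0(\F_q)\) is the group of \((q-1)\)th powers. Hence \(\kappa(\chi,S_0)=N^{1/(n-1)}\).

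The subgroup \(\Lambda'=\Lambda\cap X_*(S_0)\) has rank at least \(s-1\). An integer vector outside the hyperplane \(\sum u_i=0\) is at distance at least \(n^{-1/2}\) from it. Therefore \(\det\Lambda'\leq n^{1/2}\det\Lambda\leq\Delta^7\). Lemma~\ref{lem:lattice}(2) now gives \(N^{(s-1)/(n-1)}\leq\Delta^7\), whence \(s\leq1+7n\log\Delta/\log N\).

(3) Lemma~\ref{lem:lattice}(2) gives \(s=0\).
\end{proof}

\begin{situation}[Proof of Theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3}]
For the first two, take \(A=\F_{q^n}\), \(m=n\) and \(g=0\), and let \(f\) be the linear form which identifies \(\F_q^n\) with \(A\). Then \(w\leq\dim V\) and \(\Delta=(d+2)^{2n}\). The assertions are parts (1) and (2) of Theorem~\ref{thm:estimates}.

For Theorem~\ref{thm3}, take \(V=\A^m\), so that \(w\leq m\). Rescaling \(g\) accounts for the choice of additive character. As \(n\) is prime, the only nontrivial \(\F_q\)-subtori of \(T_0\) are \(\Gm\), the norm one torus, and \(T_0\) itself. By hypothesis, \(\chi\) has order greater than \(\Delta^{6n}\) on each of them. So part (3) applies.\qed
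\end{situation}

The next consequence involves no condition on characters, and holds for every \(n\). It says that the discrete logarithms of the points of any variety are equidistributed, with an error of square-root size.

\begin{corollary}
Let \(V\) be as in \ref{sit:intro}. Put \(M=q^n-1\), and let \(\nu(M)\) be the number of divisors of \(M\). For every generator \(\theta\) of \(\F_{q^n}^\times\) and every interval \(J\subseteq\Z/M\Z\),
\[
\Bigl|\#\{u\in J:\theta^u\in V(\F_q)\}-\frac{|J|}{M}\,\#(V(\F_q)\setminus\{0\})\Bigr|\leq(d+2)^{16n}\,\nu(M)\,(1+\log M)\,q^{\dim V/2}.
\]
\end{corollary}

\begin{proof}
Let \(\chi(\theta)=\exp(2\pi\sqrt{-1}/M)\). For \(0<|r|\leq M/2\), the \(r\)th Fourier coefficient of the indicator function of \(J\) has absolute value at most \(1/(2|r|)\), and \(\chi^r\) has order \(M/\gcd(r,M)\). Apply Theorem~\ref{thm1} to each \(\chi^r\), and use
\[
\sum_{r=1}^{M}\frac{\gcd(r,M)^{1/2}}{r}\leq\sum_{c\mid M}c^{-1/2}(1+\log M)\leq\nu(M)(1+\log M).\qedhere
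\]
\end{proof}

\section{Dependence on the order}\label{sec:order}

Two examples show that the role of the order in Theorem~\ref{thm:estimates} is not an artifact of the proof.

\begin{example}\label{ex:subfield}
Let \(n\) be even, and let \(V\) be the subspace \(\F_{q^{n/2}}\). A character \(\chi\) of order \(q^{n/2}+1\) is trivial on \(\F_{q^{n/2}}^\times\), so \(S_V(\chi)=q^{n/2}-1\). The bound of Theorem~\ref{thm1} is \(3^{16n}q^{n/4}(q^{n/2}-1)^{1/2}\). It is therefore sharp up to a factor independent of \(q\). The example also shows that Theorem~\ref{thm2} fails for composite \(n\).
\end{example}

\begin{example}\label{ex:threshold}
Let \(n\) be prime. By Dirichlet's theorem there are arbitrarily large primes \(q\equiv2\pmod{2^n-1}\). For such \(q\), the group \(\F_{q^n}^\times\) has a character \(\chi\) of order \(2^n-1\), and \(\chi^{q-1}=\chi\). The map \(x\mapsto x^q\) is \(\F_q\)-linear. So the conditions
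\[
xx'=1,\qquad y=x^q\,(x')^2\qquad(x,x',y\in\F_{q^n})
\]
define a subvariety \(V\subseteq\A^{3n}_{\F_q}\) by equations of degree at most \(3\). Take \(f=y\) and \(g=0\). Geometrically, \(V\) is a torus of dimension \(n\), and \(f\) is the isogeny \((x_i)\mapsto(x_{i+1}x_i^{-2})\), with indices modulo \(n\). Thus \(w=n\).

On \(V(\F_q)\) we have \(\chi(y)=\chi(x)^{q-2}=1\). Hence \(S(\chi)=q^n-1\), and there is no cancellation at all. A threshold exponential in \(n\) is therefore necessary in Theorem~\ref{thm:estimates}(2).
\end{example}

The second example uses nonlinear equations and auxiliary variables. It leaves room for a stronger statement about subspaces.

\begin{situation}[Problem]
\textit{Let \(\varepsilon>0\). Is it true that for all sufficiently large \(q\), all sufficiently large primes \(n\), and all affine subspaces \(V\subseteq\F_{q^n}\), every nontrivial character satisfies
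\[
|S_V(\chi)|\leq q^{\dim V/2+\varepsilon n}\,?
\]}
\end{situation}

Theorem~\ref{thm2} gives this bound for all characters outside an explicit set of size at most \(q\cdot K^n\), where \(K\) depends only on \(\varepsilon\). It says nothing about the quadratic character. The relation lattice of that character has index \(2\) in \(\Z^n\), so Theorem~\ref{thm:main} places no restriction on it.

\end{document}
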